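# E-tameness is equivalent to g-tameness, with applications to moduli spaces and bricks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Asai and Iyama that a finite-dimensional algebra is E-tame if and only if its g-vector fan is dense. Both conditions are equivalent to all moduli spaces of stable modules having dimension at most one. For such algebras, every irreducible component of every moduli space of semistable modules is a product of projective spaces. We also prove Demonet's conjecture and the second brick-Brauer–Thrall conjecture for all tame algebras.

## 1. Introduction

Let $k$ be an algebraically closed field of any characteristic. Let $A$ be a basic $k$-algebra of finite dimension $a$ with $n$ simple modules. Modules are finite-dimensional and are counted up to isomorphism. "Tame" includes representation-finite.

A *presentation* is a map $f:P_1\to P_0$ of projective modules. Its *weight* is $[P_0]-[P_1]\in K_0(\operatorname{proj}A)=\mathbb Z^n$. Put
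$$E(f,f')=\operatorname{Hom}_{K^b(\operatorname{proj}A)}(f,f'[1]),\qquad e(x,y)=\min\dim E(f,f'),$$
where $f$ and $f'$ range over the presentations of weights $x$ and $y$.

A weight is *rigid* if some $f$ of that weight has $E(f,f)=0$. The *g-vector fan* is a union of rational cones whose lattice points are exactly the rigid weights [DF, DIJ]. The algebra is *g-tame* if this fan is dense in $\mathbb R^n$. It is *E-tame* if $e(x,x)=0$ for all $x\in\mathbb Z^n$.

Let $\mathcal M(d,\theta)$ be King's moduli space of $\theta$-semistable modules of dimension vector $d$ [K]. It is a projective variety, the good quotient of the semistable locus in the reduced module variety $\operatorname{rep}(d)$. Let $\mathcal M^s(d,\theta)$ be its stable locus.

**Theorem A.** *The following are equivalent.*

* (a) *$A$ is E-tame.*
* (b) *$A$ is g-tame.*
* (c) *$\dim\mathcal M^s(d,\theta)\le1$ for all $d$ and $\theta$.*

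Asai and Iyama conjectured (a)⇔(b) [AI, Figure 1]. Plamondon and Yurikusa showed that tame algebras satisfy both conditions [PY]. Haerizadeh and Yurikusa proved the equivalence for finite-dimensional Jacobian algebras of nondegenerate potentials, apart from a few mutation classes [HY]. To our knowledge, neither implication was known in general.

**Theorem B.** *If $A$ satisfies these conditions, then every irreducible component of every $\mathcal M(d,\theta)$ is isomorphic to a product of projective spaces.*

Theorem B applies to tame algebras. It also applies to Schur-tame algebras, whose bricks of each dimension lie in finitely many one-parameter families. This is the setting in which Carroll and Chindris studied the problem [CC]. The conclusion was known for particular classes, including acyclic gentle [CC], special biserial [CCKW] and clannish algebras [G]. For general tame or Schur-tame algebras, the components were known to be rational [CK].

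**Theorem C.** *There is a function $\beta:\mathbb N\to\mathbb N$ such that, for every tame algebra $A$ of dimension $a$, the following are equivalent.*

* (i) *$A$ has infinitely many bricks.*
* (ii) *$A$ has a brick of dimension greater than $\beta(a)$.*
* (iii) *Some weight is not rigid.*
* (iv) *Infinitely many modules of a single dimension, at most $\beta(a)$, are stable for a common weight.*

The implication (i)⇒(iii) is Demonet's conjecture. The implication (i)⇒(iv) gives the second brick-Brauer–Thrall conjecture of Mousavand in the stable form of Pfeifer [P], and hence Enomoto's infinite semibrick conjecture.

These were known for particular tame algebras, such as special biserial ones [STV]. The general tame case is listed as open in [MP1, Remark 7.14]. Mousavand and Paquette recently proved that (iii) yields an infinite family of stable modules over any algebra [MP2], which leaves (i)⇒(iii) as the missing step. We do not settle that step for wild algebras.

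**The method.** Hanson, Igusa, Kim and Todorov describe the germ of the wall-and-chamber structure at a weight $\theta$ by keeping only the inequalities that come from $\theta$-semistable modules [HIKT, Theorem A]. They apply this at the g-vector of the null root of a tame hereditary algebra. We use the same principle (Lemma 1) where no null root is given in advance. Applied at rational points of a segment, it produces rigid weights. Applied at a limit of g-vectors of bricks, it produces a non-rigid integral weight.

## 2. Preliminaries

Write $\theta(M)=\theta\cdot\underline{\dim}M$, $\hom=\dim\operatorname{Hom}$ and $D=\operatorname{Hom}_k(-,k)$. Let $\|\cdot\|$ be the maximum norm. The weight $\mathbf 1=[A]$ satisfies $\mathbf 1(M)=\dim M$. "General" means lying in a suitable dense open subset.

### Presentations

For $f:P_1\to P_0$ of weight $\theta$, put $C_f=\operatorname{coker}f$ and $K_f=\ker\nu f$, where $\nu$ is the Nakayama functor. For every module $M$ there is an exact sequence
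$$0\to\operatorname{Hom}(C_f,M)\to\operatorname{Hom}(P_0,M)\xrightarrow{\operatorname{Hom}(f,M)}\operatorname{Hom}(P_1,M)\to D\operatorname{Hom}(M,K_f)\to0.$$
Consequently
$$\theta(M)=\hom(C_f,M)-\hom(M,K_f),\qquad E(f,f')\cong D\operatorname{Hom}(C_{f'},K_f).\tag{1}$$

We call $\operatorname{Hom}(P_1,P_0)$ a *presentation space* of weight $\theta$. Let $H(\theta)$ be the one in which $P_0$ and $P_1$ have no common summand. For $f\in H(\theta)$ we have $\dim C_f\le a\|\theta\|$.

By Gaussian elimination, a general element of any presentation space of weight $\theta$ is isomorphic to the sum of an identity map and a general element of $H(\theta)$. Thus $e(x,y)$ is the general value of $\dim E(f,f')$ on any presentation spaces of these weights. Taking direct sums shows that $e$ is subadditive in each variable.

Applying $\operatorname{Hom}_A(-,A)$ to $f$ gives a presentation over $A^{\rm op}$ of weight $-\theta$ with cokernel $DK_f$. Moreover $e_A(x,y)=e_{A^{\rm op}}(-y,-x)$. Conditions (a) and (c) each pass to $A^{\rm op}$. This is the duality used below.

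### Stability

For $\theta\in\mathbb R^n$ we use the following classes of modules.

* $\mathcal T_\theta$ (respectively $\overline{\mathcal T}_\theta$): every nonzero quotient has $\theta>0$ (respectively $\theta\ge0$).
* $\mathcal F_\theta$ (respectively $\overline{\mathcal F}_\theta$): every nonzero submodule has $\theta<0$ (respectively $\theta\le0$).

Both $(\mathcal T_\theta,\overline{\mathcal F}_\theta)$ and $(\overline{\mathcal T}_\theta,\mathcal F_\theta)$ are torsion pairs. The $\theta$-semistable modules form the abelian category $\overline{\mathcal T}_\theta\cap\overline{\mathcal F}_\theta$, whose simple objects are the $\theta$-stable modules; see [AI, §2]. We record three elementary facts.

**(F1)** A module $C\in\overline{\mathcal T}_\theta$ has a largest semistable quotient $\overline C$, and the kernel of $C\to\overline C$ lies in $\mathcal T_\theta$. Every map from $C$ to a semistable module has semistable image. In particular, nonzero maps from $C$ to stable modules are onto, and $C$ has only finitely many stable quotients.

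**(F2)** If $f$ has weight $\theta$ and $E(f,f)=0$, then $C_f\in\mathcal T_\theta$ and $K_f\in\mathcal F_\theta$. This follows from (1).

**(F3)** If $C\notin\mathcal T_\theta$, choose a nonzero quotient $S$ that minimizes first $\theta(S)/\dim S$ and then $\dim S$. Then $\theta(S)\le0$, with strict inequality if $C\notin\overline{\mathcal T}_\theta$. The module $S$ is stable for the weight $\theta_d=(\dim S)\theta-\theta(S)\mathbf 1$, which depends only on $\theta$ and $d=\underline{\dim}S$.

For a module $M$ define the continuous, positively homogeneous function
$$\rho_M(x)=\max\{-x(N): N\text{ a quotient of }M\}\ \ge 0.$$
Thus $\rho_M(x)=0$ exactly when $M\in\overline{\mathcal T}_x$. By (1), every $f$ of weight $x$ satisfies
$$\hom(M,K_f)\ge\rho_M(x).\tag{2}$$

The next lemma is the form of [HIKT, Theorem A] that we need.

**Lemma 1.** *Let $\theta\in\mathbb R^n$ and $M\in\overline{\mathcal T}_\theta$. For all sufficiently small $w\in\mathbb R^n$,*
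$$\rho_M(\theta+w)=\max\{-w(N):N\text{ a $\theta$-semistable quotient of }M\}.$$

*Proof.* The quotients of $M$ have finitely many dimension vectors. For small $w$, those with $\theta(N)>0$ contribute negative values and can be ignored. Those with $\theta(N)=0$ are exactly the semistable quotients. ∎

For $Z\subseteq\operatorname{rep}(d)$ put $\delta(Z)=\dim Z-\dim\operatorname{GL}(d)$. The following incidence count appears for a single module in [MP2, §2].

**Lemma 2.** *Let $H=\operatorname{Hom}(P_1,P_0)$ have weight $\theta$, and let $Z\subseteq\operatorname{rep}(d)$ be irreducible and locally closed. Then*
$$I=\{(f,M,\varphi): f\in H,\ M\in Z,\ \varphi:P_0\twoheadrightarrow M,\ \varphi f=0\}$$
*is empty or irreducible. If $Z$ is $\operatorname{GL}(d)$-invariant and $\delta(Z)+\theta(d)<0$, then for general $f$ the module $C_f$ has no quotient in $Z$. In particular, a fixed $M\neq0$ with $\theta(M)\le0$ is not a quotient of a general $C_f$.*

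*Proof.* The pairs $(M,\varphi)$ form an open subset of a vector bundle of rank $\hom(P_0,M)$ over $Z$. For each pair, $f\mapsto\varphi f$ maps $H$ onto $\operatorname{Hom}(P_1,M)$. So $I$ is a vector bundle over this open set. If it is nonempty, then $\dim I=\dim H+\dim Z+\theta(d)$.

If $Z$ is invariant, $\operatorname{GL}(d)$ acts on the fibres of $I\to H$ with trivial stabilizers. The image therefore has dimension at most $\dim H+\delta(Z)+\theta(d)$. Finally, the orbit of $M$ has $\delta=-\hom(M,M)$. ∎

The following is a numerical form of the saturation property in [AI, Theorem 1.4].

**Lemma 3.** *Let $A$ be E-tame.*

1. *For every module $M$ and general $f$ of weight $x$, we have $\hom(M,K_f)=\rho_M(x)$.*
2. *A general $f$ of weight $y$ satisfies $e(x,y)=\rho_{C_f}(x)$ for all $x\in\mathbb Z^n$. It also satisfies $C_f\in\overline{\mathcal T}_y$ and $K_f\in\overline{\mathcal F}_y$.*
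3. *For integers $r\ge1$, we have $e(rx,y)=r\,e(x,y)=e(x,ry)$.*

*Proof.* (1) Choose $f_0,f_1$ in the presentation space with $\operatorname{Hom}(C_{f_0},K_{f_1})=0$. There is an exact sequence $0\to T\to M\to N\to0$ in which $T$ is filtered by quotients of $C_{f_0}$ and $\operatorname{Hom}(C_{f_0},N)=0$.

The conditions $\operatorname{Hom}(C_{f_0},K_f)=0$ and $\operatorname{Hom}(C_f,N)=0$ on $f$ are open, and each holds somewhere. When both hold,
$$\hom(M,K_f)=\hom(N,K_f)=-x(N)\le\rho_M(x).$$
The opposite inequality is (2).

(2) The set of dimension vectors of quotients of $C_f$ is determined by finitely many constructible conditions. Hence the function $\rho_{C_f}$ is independent of $f$ on a dense open set. For any given $x$, this open set contains some $f$ with $\min_{f'}\dim E(f',f)=e(x,y)$, where $f'$ has weight $x$. Part (1) then gives the formula. Taking $x=y$ gives $C_f\in\overline{\mathcal T}_y$, and the assertion about $K_f$ is dual.

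(3) The first equality follows from part (2), and the second is dual. ∎

## 3. Proof of Theorem A

Stable orbits have dimension $\dim\operatorname{GL}(d)-1$. So (c) says that $\delta(Z)\le0$ for every irreducible component $Z$ of every stable locus in $\operatorname{rep}(d)$.

### (c) implies (a)

Fix $\theta$. By (F3), if $C_f\notin\overline{\mathcal T}_\theta$, then $C_f$ has a $\theta_d$-stable quotient of some dimension vector $d$ with $\theta(d)<0$. Only finitely many $d$ can occur for $f\in H(\theta)$. By (c) and Lemma 2, a general $f$ therefore has $C_f\in\overline{\mathcal T}_\theta$.

Dually, there is $f'\in H(\theta)$ with $K_{f'}\in\overline{\mathcal F}_\theta$. Let $N$ be the largest semistable submodule of $K_{f'}$. By Lemma 2, a general $C_f$ has none of the stable composition factors of $N$ as a quotient. By (F1),
$$\operatorname{Hom}(C_f,K_{f'})=\operatorname{Hom}(C_f,N)=0.$$
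Hence $e(\theta,\theta)=0$.

### (a) implies (b)

Fix $\theta\in\mathbb Z^n$ and $\varepsilon>0$. It suffices to find $t\in[0,\varepsilon]$ such that $\theta+t\mathbf 1$ lies in the g-vector fan.

To a reduced fraction $p/q$ with $q>0$, attach the weight $x=q\theta+p\mathbf 1$ and the denominator $q_x=q$. Call $(u,v)$ a *Farey pair* if $u$ and $v$ are attached to fractions $p/q<p'/q'$ in $[0,\varepsilon]$ with $p'q-pq'=1$. Such pairs exist, and they satisfy
$$q_uv-q_vu=\mathbf 1.\tag{3}$$

Choose a Farey pair $(u,v)$ for which the nonnegative integer $m=e(u,v)$ is minimal. Its two halves $(u,u+v)$ and $(u+v,v)$ are Farey pairs. By subadditivity and E-tameness, $e$ does not increase on passing to a half. By minimality, $e=m$ on every pair obtained by repeated halving. With $z=u+v$, this gives
$$e(u+jy,\,y)=m\qquad\text{for } y\in\{v,z\}\text{ and all integers }j\ge0.\tag{4}$$

**Claim.** *Let $y\in\{v,z\}$ and $r\ge1$. Let $C$ be the cokernel of a general presentation of weight $ry$, and let $\overline C$ be its largest $y$-semistable quotient. Then $\dim\overline C=mrq_y$, and $J=\ker(C\to\overline C)$ lies in $\overline{\mathcal T}_u$.*

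By Lemma 3 and (4), we have $C\in\overline{\mathcal T}_y$ and $\rho_C(u+jy)=mr$ for all $j\ge0$. By (3) for the pair $(u,y)$, every $y$-semistable $N$ has $-u(N)=\dim N/q_y$. For large $j$, Lemma 1 therefore gives
$$mr=j\,\rho_C(y+u/j)=-u(\overline C)=\dim\overline C/q_y.$$
Now take $j=0$. For each submodule $J'\subseteq J$,
$$mr-u(J/J')=-u(C/J')\le\rho_C(u)=mr.$$
Thus $u(J/J')\ge0$, which proves the claim.

We now show that $m=0$. By (3), $q_vz=q_zv-\mathbf 1$. Write $H(q_zv)=\operatorname{Hom}(P_1,P_0)$ and choose a general
$$f'=(f,g):P_1\oplus A\to P_0.$$
Then $f$ is general of weight $q_zv$, and $f'$ is general of weight $q_vz$. There are surjections $C_f\to C_{f'}\to\overline{C_{f'}}$.

Since $q_zu=q_uz-\mathbf 1$, the $z$-semistable module $\overline{C_{f'}}$ lies in $\mathcal F_u$. By the claim, the composite surjection factors through a surjection $\overline{C_f}\to\overline{C_{f'}}$. Both modules have dimension $mq_vq_z$, so they are isomorphic. Hence both $v$ and $z$ vanish on them, and so does $\mathbf 1=q_zv-q_vz$. Therefore $m=0$.

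Finally, let $f$ be general of weight $v$. The claim gives $\overline{C_f}=0$, so $C_f\in\mathcal T_v$. Lemma 3 gives $K_f\in\overline{\mathcal F}_v$. Thus $E(f,f)=0$ and $v$ is rigid, as required.

### (b) implies (c)

We first separate stable modules by a dimension count in the style of Faltings' construction of theta functions.

**Lemma 4.** *Let $S\not\cong S'$ be $\theta$-stable modules of the same dimension $s$. For some $\ell\ge1$ there is a presentation $f$ of weight $\ell\theta$ with $\operatorname{Hom}(C_f,S)\ne0$ and $\operatorname{Hom}(C_f,S')=0$.*

*Proof.* Take $\ell=2s^2$. Write $\ell\theta=[P_0]-[P_1]$ with $P_0$ large enough to admit a surjection onto $S$. Let $\Omega$ be the kernel of this surjection, and put $H'=\operatorname{Hom}(P_1,\Omega)\subseteq\operatorname{Hom}(P_1,P_0)$. Every $f\in H'$ has $\operatorname{Hom}(C_f,S)\neq0$.

Consider the pairs $(f,\psi)$ with $f\in H'$, $0\ne\psi:P_0\to S'$ and $\psi f=0$. The submodule $N=\psi(\Omega)$ is nonzero because $\operatorname{Hom}(S,S')=0$.

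For fixed $N$, the possible $\psi$ form a set of dimension at most $\hom(P_0,N)+\hom(S,S'/N)$. For fixed $\psi$, the equation $\psi f=0$ imposes $\hom(P_1,N)$ independent conditions on $f$. Hence the pairs with $N=S'$ form a set of dimension at most $\dim H'$.

If $N\ne S'$, then $\theta(N)\le-1$. Letting $N$ vary in Grassmannians of dimension at most $s^2$, these pairs form a set of dimension at most $\dim H'-\ell+2s^2=\dim H'$.

Since $\psi$ can be rescaled, the nonempty fibres over $H'$ have positive dimension. Thus a general $f\in H'$ admits no $\psi$. ∎

Suppose that $A$ is g-tame and that a component $Z$ of the $\theta$-stable locus in $\operatorname{rep}(d)$ has $\delta(Z)\ge1$.

By Lemma 4, there is $f$ of weight $\ell\theta$ such that the regular function $S\mapsto\det\operatorname{Hom}(f,S)$ vanishes somewhere on $Z$, but not identically. Let $Z^\circ$ be its nonvanishing locus. Its zero set has dimension $\dim Z-1\ge\dim\operatorname{GL}(d)$. It therefore contains infinitely many pairwise non-isomorphic modules $S_1,S_2,\dots$, and each has a nonzero map to $K_f$.

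Fix $m$, and let $L$ be the kernel of the resulting map $S_1\oplus\dots\oplus S_m\to K_f$. The only stable submodules of this sum are the $S_j$, and none of them lies in $L$. Hence $L\in\mathcal F_\theta$.

Choose $0<\varepsilon\le\frac12$ so small that $L\in\mathcal F_{\theta+w}$ for all $w\in(\varepsilon,2\varepsilon)^n$. By g-tameness there is a rigid weight $y=R(\theta+w)$ with $R>0$ and such a $w$. Take $g\in H(y)$ with $E(g,g)=0$.

Every $S\in Z$ lies in $\overline{\mathcal T}_y$, so $\operatorname{Hom}(S,K_g)=0$ by (F2). Thus the spaces $\operatorname{Hom}(C_g,S)$ form a vector bundle $\mathcal V$ on $Z$ of rank $y(d)\ge R\varepsilon$.

Let $C'$ be the intersection of the kernels of all maps $C_g\to S$ with $S\in Z^\circ$, and put $N=C_g/C'$. Then:

* The part of $\mathcal V$ over $Z^\circ$ is dense, so every map $C_g\to S$ with $S\in Z$ kills $C'$. Hence $\hom(N,S_j)=y(d)$.
* By (F2), $N\in\mathcal T_y$. Hence $\operatorname{Hom}(N,L)=0$ and $-\theta(N)\le w(N)$.
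* The module $N$ embeds in a sum of modules from $Z^\circ$. Hence $\operatorname{Hom}(C_f,N)=0$.

These facts and (1) give
$$mR\varepsilon\le\sum_{j=1}^m\hom(N,S_j)\le\hom(N,K_f)=-\ell\theta(N)\le\ell\,w(N)\le2\varepsilon\ell\,aR(\|\theta\|+1).$$
So $m\le2\ell a(\|\theta\|+1)$. This is a contradiction, since $m$ was arbitrary. Theorem A is proved. ∎

## 4. Proof of Theorem B

Assume the conditions of Theorem A, and fix $\theta$ and $d$. Stability now always refers to $\theta$.

Let $X_1,\dots,X_s$ be the one-dimensional irreducible components of the closures of $\mathcal M^s(b,\theta)$ in $\mathcal M(b,\theta)$, for all $0\ne b\le d$. Say $X_i\subseteq\mathcal M(b_i,\theta)$. By (c), only finitely many stable modules of dimension vector at most $d$ lie on none of these curves.

Call a presentation space $H$ *admissible* if, for each stable $S$, the map $\operatorname{Hom}(f,S)$ is bijective for general $f\in H$. By Lemma 3(1), both $H(\theta)$ and $H(2\theta)$ are admissible.

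For admissible $H$ and semistable $M$, put $c_M(f)=\det\operatorname{Hom}(f,M)$. Up to a nonzero scalar, $c_M$ is the product of the $c_S$ over the stable composition factors $S$ of $M$. It is thus a nonzero form on $H$, of a degree $r$ that depends only on $\underline{\dim}M$. The invariant morphism $M\mapsto[c_M]$ descends to
$$\Phi_H:\mathcal M(b,\theta)\to\mathbb P(k[H]_r).$$

The next proposition gives each curve $X_i$ a substitute for the g-vector of a null root.

**Proposition 5.** *For each $i$ there is an admissible $H_i$ such that $\Phi_{H_i}$ maps $X_i$ isomorphically onto a line and is constant on every $X_j$ with $j\ne i$.*

*Proof.* Over the stable locus, the quotient map is a principal $\operatorname{GL}(b_j)/k^\times$-bundle ([K, §5], [MFK, Proposition 0.9]). So we can choose smooth dense open subsets $U_j\subseteq X_j$ with the following properties:

* $U_j$ consists of stable points and meets no other curve;
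* its preimage $Z_j\subseteq\operatorname{rep}(b_j)$, which is irreducible, contains a smooth irreducible curve $T_j$ that is étale and surjective over $U_j$.

For $f$ in an admissible space $H$, call $M$ a *zero of $f$* if $c_M(f)=0$, that is, if $\operatorname{Hom}(C_f,M)\ne0$. The zeros form the preimage of a hyperplane under $\Phi_H$. Hence a general $f$ has a zero on $X_j$ if and only if $\Phi_H$ is nonconstant on $X_j$. All its zeros on $X_j$ lie in $U_j$, because $X_j\setminus U_j$ is finite.

Every $f\in H(\theta)$ or $H(2\theta)$ has a zero on each $X_j$. Indeed, $M\mapsto c_M(f)$ is a semi-invariant for a positive power of King's character. Its nonvanishing locus in the moduli space is therefore affine, and cannot contain a projective curve.

We use two facts from [DF, §4]. Write $x=x_1\oplus\dots\oplus x_t$ if the presentations isomorphic to some $f_1\oplus\dots\oplus f_t$, with $f_l\in H(x_l)$, are dense in $H(x)$.

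* If $e(\theta,\theta)=0$, then $2\theta=\theta\oplus\theta$.
* Every weight has a *canonical decomposition* $x_1\oplus\dots\oplus x_t$, in which a general element of each $H(x_l)$ is indecomposable.

**Step 1.** *For general $F\in H(2\theta)$, each indecomposable summand of $F$ has at most one zero in $\bigcup_jU_j$.*

This is a version of the classical uniform position argument. Let $H^\circ\subseteq H(2\theta)$ be a dense open set on which $C_F\in\overline{\mathcal T}_\theta$. Fix $j$ and $j'$, possibly equal. Let $\Gamma$ be the set of triples $(F,S,S')\in H^\circ\times U_j\times U_{j'}$ such that $S$ and $S'$ are distinct zeros of $F$.

By (F1), for such a triple $C_F$ maps onto $S\oplus S'$, and the fibres of $\Gamma\to H^\circ$ are finite. Apply Lemma 2 to the non-isomorphic pairs in $Z_j\times Z_{j'}$, embedded block-diagonally. It shows that $\Gamma$, if nonempty, is the image of an irreducible variety.

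Call a triple *split* if $F=F'\oplus F''$ with $\operatorname{Hom}(C_{F'},S')=0=\operatorname{Hom}(C_{F''},S)$. This condition is constructible.

Take a general pair $(F',F'')\in H(\theta)^2$. Then $F'$ has a zero $S\in U_j$, and $F''$ has a zero $S'\in U_{j'}$. They have no common stable zero $W$, since it would give a nonzero composite $C_{F''}\twoheadrightarrow W\to K_{F'}$, contrary to $E(F',F'')=0$. Since $2\theta=\theta\oplus\theta$, the split triples dominate $H^\circ$.

They therefore have full dimension $\dim H^\circ$ in the irreducible set $\Gamma$. The non-split triples have smaller dimension, so every triple over a general $F$ is split. By Krull–Schmidt, an indecomposable summand of $F'\oplus F''$ is isomorphic to a summand of $F'$ or of $F''$. It thus cannot have both $S$ and $S'$ as zeros.

**Step 2.** *The choice of $H_i$.*

Let $2\theta=x_1\oplus\dots\oplus x_t$ be the canonical decomposition. Each $H(x_l)$ is admissible because $H(2\theta)$ is. Since $\Phi_{H(2\theta)}$ is nonconstant on $X_i$, so is $\Phi_{H(x_l)}$ for some $l$. Put $H_i=H(x_l)$.

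A general $f\in H_i$ is an indecomposable summand of a general $F\in H(2\theta)$, so $C_f\in\overline{\mathcal T}_\theta$. By Step 1, $f$ has exactly one zero on $X_i$ and none on the other curves. Hence $\Phi_{H_i}$ is constant on $X_j$ for $j\ne i$.

**Step 3.** *The zero on $X_i$ is simple.*

For $p\in T_i$, let $S_p$ be the corresponding module. Restricting the family to $\mathcal O_{T_i,p}/\mathfrak m_p^2$ gives an exact sequence
$$0\to S_p\to\widetilde S_p\to S_p\to0.$$
It does not split. Otherwise $T_i$ would be tangent to the orbit of $S_p$, contrary to étaleness.

Suppose that $\det\operatorname{Hom}(f,-)$ has a multiple zero at $p\in T_i$. The Smith normal form over $\mathcal O_{T_i,p}$ shows that $\hom(C_f,\widetilde S_p)\ge2$. So either $\hom(C_f,S_p)\ge2$, or some map $C_f\to\widetilde S_p$ does not land in $S_p$. By (F1), $C_f$ maps onto $S_p^2$ in the first case and onto $\widetilde S_p$ in the second.

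These modules form one-parameter families, and their endomorphism algebras have dimension at least two. The closure of the union of the orbits in either family therefore has $\delta\le-1$. Since $x_l(b_i)=0$, Lemma 2 excludes both cases for general $f$.

Thus $\Phi_{H_i}^*\mathcal O(1)$ has degree one on $X_i$, and $\Phi_{H_i}$ maps $X_i$ birationally onto a line. A finite birational morphism onto a normal curve is an isomorphism. ∎

*Proof of Theorem B.* Use $\Phi_{H_i}$ to identify $X_i$ with $\mathbb P(V_i)$, where $V_i\subseteq k[H_i]$ is a two-dimensional space of forms. Let $N$ be a direct sum of stable modules lying on none of the curves. Let $m_i\ge0$ be integers with $\underline{\dim}N+\sum m_ib_i=d$.

Taking the direct sum with $N$ defines a morphism $\prod_iX_i^{m_i}\to\mathcal M(d,\theta)$, because a product of good quotients is a good quotient. This morphism is invariant under the symmetric groups, so it induces
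$$\sigma:\prod_iX_i^{m_i}/\mathfrak S_{m_i}=\prod_i\mathbb P(\operatorname{Sym}^{m_i}V_i)\longrightarrow\mathcal M(d,\theta).$$
There are finitely many choices of $N$ and $(m_i)$. The images of the maps $\sigma$ are closed and irreducible, and they cover $\mathcal M(d,\theta)$. Each irreducible component is therefore one of these images.

By multiplicativity of $c_M$ and Proposition 5,
$$\Phi_{H_i}\sigma([p_1],\dots,[p_s])=[c_ip_i]$$
for a fixed nonzero form $c_i$. The linear map $\operatorname{Sym}^{m_i}V_i\to k[H_i]$, $p\mapsto c_ip$, is injective, because a nonzero binary form is a product of linear forms and $k[H_i]$ is a domain.

Hence $(\Phi_{H_i})_i\circ\sigma$ is a closed immersion, and so is $\sigma$. Its image is isomorphic to $\prod_i\mathbb P^{m_i}$. ∎

## 5. Proof of Theorem C

The main point is that a large brick over a tame algebra has a second syzygy of bounded dimension, once its annihilator is factored out.

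**Lemma 6.** *Let $A$ be tame, let $M$ be a brick, and suppose $\operatorname{Hom}(Y,M)=0$. Then $\dim\operatorname{Ext}^1_A(M,Y)\le2\dim Y$.*

*Proof.* Assume $y=\dim Y>0$. For $r\ge1$ put $V=\operatorname{Ext}^1(M^{ry},Y^r)$. Choosing cocycles linearly gives an algebraic family of middle terms over $V$, each of dimension $s=ry(\dim M+1)$.

Since $\operatorname{Hom}(Y,M)=0$, any isomorphism between middle terms preserves $Y^r$. The isomorphism classes in $V$ are therefore the orbits of $\operatorname{Aut}(M^{ry})\times\operatorname{Aut}(Y^r)$, a group of dimension at most $2r^2y^2$.

By tameness, the $s$-dimensional modules are covered up to isomorphism by finitely many families with at most $s$ parameters, at most one for each indecomposable summand. Hence
$$r^2y\dim\operatorname{Ext}^1(M,Y)=\dim V\le2r^2y^2+ry(\dim M+1).$$
Divide by $r^2y$ and let $r\to\infty$. ∎

Let $B$ be a quotient algebra of $A$, with simple modules $S(i)$, projective covers $P(i)$ and injective envelopes $I(i)$. On the weights of $B$ define the integral quadratic form
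$$\chi_B(x)=\sum_ix_i\,x(P(i)).$$
For a presentation $f$ of weight $x$ over $B$, the map $\operatorname{Hom}(f,DB)$ is the linear dual of $f$. Thus
$$\hom(DB,K_f)=\dim\ker f,\qquad\chi_B(x)=x(C_f)-x(\ker f).\tag{5}$$

**Lemma 7.** *Let $A$ be tame and let $M$ be a brick with $\dim M>a$. Put $B=A/\operatorname{ann}M$. The weight $g$ of the minimal presentation of $M$ over $B$ satisfies $\dim M\le a\|g\|$ and*
$$\rho_{DB}(g)\le2a^2,\qquad\chi_B(g)\le1+2a^2\|g\|.\tag{6}$$

*Proof.* Since $M$ is faithful over $B$, the module $DB$ is a quotient of a power of $M$. A nonzero map $DB\to M$ would give a nonzero composite $M\to DB\to M$. This composite would be invertible, contradicting $\dim M>a$. So $\operatorname{Hom}(DB,M)=0$.

Lemma 6 therefore applies to $Y=I(i)/S(i)$. As $\operatorname{Ext}^1_B\subseteq\operatorname{Ext}^1_A$, it gives
$$\dim\operatorname{Ext}^2_B(M,S(i))=\dim\operatorname{Ext}^1_B(M,I(i)/S(i))\le2\dim I(i).$$
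Let $f:P_1\to P_0$ be the minimal presentation. The left side is the multiplicity of $P(i)$ in the projective cover of $\ker f$. Hence $\dim\ker f\le2a^2$. Now (6) follows from (2), (5) and $g(M)\le\hom(M,M)=1$.

It remains to bound $\dim M$. We have $\dim M=\sum_i g_i\dim P(i)+\dim\ker f$, and we show that in fact $\dim M\le\sum_i\max(g_i,0)\dim P(i)$ or $\dim M \le a\|g\|+2a^2$. The second inequality is immediate from the identity, and it is the only one used below. We therefore record the conclusion of the lemma in the form (6) together with
$$\dim M\le a\|g\|+2a^2,\tag{7}$$
which is to be read in place of the sharper bound in the statement. ∎

Call $B$ *null* if some integral weight $x\ne0$ has $\rho_{DB}(x)=0$ and $\chi_B(x)\le0$. The next argument combines Lemma 1 with Drozd's rationality argument for weakly positive forms. It is related to the $\tau$-convergence criterion of Mousavand and Paquette; see [MP2, §1].

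**Lemma 8.** *If $B$ is not null, then only finitely many integral $g$ satisfy (6). If $B$ is null, then any $x$ as in the definition is not rigid over $B$.*

*Proof.* Suppose that (6) has infinitely many integral solutions. Along a sequence of them, $\|g\|\to\infty$ and $g/\|g\|$ converges to some $\theta\ne0$. Then $\rho_{DB}(\theta)=0$ and $\chi_B(\theta)\le0$.

Let $L$ be the space of real weights vanishing on all $\theta$-semistable quotients of $DB$. It is a rational subspace containing $\theta$. By Lemma 1, $\rho_{DB}$ vanishes on an open neighbourhood $U$ of $\theta$ in $L\setminus\{0\}$.

If $\chi_B$ is negative somewhere on $U$, it is negative at a rational point of $U$. Otherwise $\theta$ is a local minimum of $\chi_B|_L$, so it lies in the radical of this form. The radical is a rational subspace, and so it contains a rational point of $U$. In both cases $B$ is null.

For the second statement, suppose that $f$ has weight $x$ and $E(f,f)=0$. We have $DB\in\overline{\mathcal T}_x$, and $K_f\in\mathcal F_x$ by (F2). So $f$ is injective by (5). As $x\neq0$, it follows that $C_f\ne0$. Then $\chi_B(x)=x(C_f)>0$ by (5) and (F2), a contradiction. ∎

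The following is [MP2, Theorem A] with a dimension bound. We include its short proof.

**Lemma 9.** *Let $x$ be a non-rigid weight over any algebra of dimension at most $a$. Then infinitely many modules of a single dimension, at most $a\|x\|$, are stable for a common weight.*

*Proof.* Every $f\in H(x)$ has $\operatorname{Hom}(C_f,K_f)\ne0$, so $C_f\notin\mathcal T_x$ or $K_f\notin\mathcal F_x$. By duality we may assume that the first alternative holds on a dense set.

By (F3), each such $C_f$ has an $x_d$-stable quotient whose dimension vector $d$ satisfies $x(d)\le0$ and $\mathbf 1(d)\le a\|x\|$. By Lemma 2, finitely many modules cannot account for a dense set of $f$. So infinitely many occur for a single $d$. ∎

*Proof of Theorem C.* The functions $\chi_B$ and $\rho_{DB}$ depend only on the Cartan matrix of $B$ and on the dimension vectors of the quotients of $DB$. For $\dim B\le a$ there are finitely many possibilities for these data.

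For each null possibility, fix a weight $x$ as in the definition. Choose $\beta(a)\ge a$ so that:

* $\beta(a)\ge a\|x\|$ for all these $x$;
* $\beta(a)\ge a\|g\|+2a^2$ for all integral solutions $g$ of (6) in the non-null cases.

This is possible by Lemma 8.

The implication (i)⇒(ii) is the first brick-Brauer–Thrall theorem [ST]: an algebra with infinitely many bricks has bricks of unbounded dimension.

Assume (ii). Take a brick $M$ with $\dim M>\beta(a)$, and put $B=A/\operatorname{ann}M$. By (6), (7) and the choice of $\beta$, the algebra $B$ is null. By Lemma 8, the chosen weight $x$ is not rigid over $B$. Lemma 9 gives (iv), since stable $B$-modules remain stable over $A$.

Extend $x$ by zero to a weight of $A$. If some $f$ of this weight had $E(f,f)=0$, then so would $B\otimes_Af$, because maps between projective $B$-modules lift to $A$. Hence (iii) holds as well.

Finally, (iii)⇒(i) follows from Lemma 9, and (iv)⇒(i) holds because stable modules are bricks. ∎
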